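# Graph algebras modulo $p$ and the Andersen–Masbaum–Ueno conjecture for $\mathrm{SU}(N)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The graph algebra $\mathcal L_{g,0}$ of combinatorial quantization gives rise to two families of representations of the mapping class group of a surface with one boundary component: the Witten–Reshetikhin–Turaev (WRT) representations, and the non-semisimple representations attached to restricted quantum groups. We relate them by reduction modulo a prime, and we apply this to the conjecture of Andersen, Masbaum and Ueno (AMU) that pseudo-Anosov classes have infinite order at all large levels.

First, we show that the Brauer character of the WRT representation of $\mathrm{SU}(N)$ at level $p^en$ is governed by the restricted graph algebra at level $n$ and by the action on homology.

Second, let $f$ be a mapping class with no root of unity among its homological eigenvalues. For every $N\geq2$, we prove that $f$ has infinite order at a set of levels of density one. If the characteristic polynomial of $f$ has no cyclotomic factor modulo any prime, then $f$ has infinite order at every large level. This gives entire cosets of the Torelli group which satisfy the AMU conjecture in every rank.

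## 1. Introduction

Let $\Sigma$ be a compact oriented surface of genus $g\geq1$ with one boundary component. The graph algebra $\mathcal L_{g,0}$ is due to Alekseev–Grosse–Schomerus [AGS] and Buffenoir–Roche [BR]. With a modular gauge algebra it yields the WRT representations of $\mathrm{MCG}(\Sigma)$ [AS]. Faitg [F] showed that with a non-semisimple gauge algebra it yields those of Lyubashenko. In this paper we use the non-semisimple theory to study the order of mapping classes in the semisimple one.

Section 1.1 gives the context. The results are stated in sections 1.2 and 1.3, and section 1.4 lists what remains open.

### 1.1 Quantum representations and pseudo-Anosov classes

Fix $N\geq2$. For each integer $r>N$, which we call the level (the Chern–Simons level is $r-N$), and each color $\lambda$ of the boundary, the $\mathrm{SU}(N)$ theory gives a projective representation $\rho_{r,\lambda}$ of $\mathrm{MCG}(\Sigma)$. We say that $r$ is *exceptional* for a mapping class $f$ if $\rho_{r,\lambda}(f)$ has finite order for every $\lambda$. With the convention of [DK] on colors, the conjecture of [AMU] on orders reads as follows.

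**Conjecture (AMU).** *A pseudo-Anosov class has only finitely many exceptional levels.*

Several methods have given cases of this conjecture and of its analogue for other surfaces.

- In [AMU], [S] and [EJ], suitable colors give representations of fixed dimension with a homological limit. This treats the four-holed sphere, the one-holed torus (for $N=2$), and certain classes on spheres with more holes.
- In [MS], certain point-pushing classes are treated for $N=2$, through the asymptotics of traces.
- In [DK] and [KM], infinite families in higher genus are obtained for $N=2$ and odd levels. They are monodromies of manifolds whose Turaev–Viro invariants are known to grow exponentially.
- In [D], the derived subgroup of the Johnson kernel is treated for $N=2$ and prime levels, through an $h$-adic expansion.

For $N\geq3$ and $g\geq2$, we know of no pseudo-Anosov class for which the conjecture was established.

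### 1.2 Reduction modulo $p$

The algebra $\mathcal M_r$ is the graph algebra of the semisimple theory at level $r$. A mapping class $f$ acts on it by conjugation by $\bigoplus_\lambda\rho_{r,\lambda}(f)$. The algebra $\bar{\mathcal L}_n$ is the restricted graph algebra at level $n$. For $N=2$ it is the algebra $\mathcal L_{g,0}(\bar U_q(\mathfrak{sl}_2))$ of [F], with $q$ of order $2n$.

Let $\Delta_f$ be the characteristic polynomial of $f$ on $H_1(\Sigma)$. Given a prime $p$, let $t_1,\dots,t_{2g}$ be the Brauer lifts of its roots modulo $p$. We write $\mathrm{ch}_f$ for the Brauer character of $f$, graded by weights. It is a function on the maximal torus, and $T_r^{\mathrm{reg}}$ denotes the set of Verlinde points of that torus. Precise definitions are in section 2.

**Theorem 4.2.** *Let $r=p^en$ and assume that $p\nmid\Delta_f(1)$. There is a constant $\kappa$ such that, for all $y\in T_r^{\mathrm{reg}}$,*
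$$\kappa\;\mathrm{ch}_f(\mathcal M_r)(y)\prod_{i=1}^{2g}\prod_{\alpha\ \mathrm{root}}(1-t_iy^{n\alpha})=\mathrm{ch}_f(\bar{\mathcal L}_n)(y).$$

For $N=2$ and $r=p$, the reduction of the WRT representations modulo $p$ was determined by Gilmer and Masbaum [GM]. The homological factor is an analogue of the Alexander polynomial in the Melvin–Morton–Rozansky formula and in its version at roots of unity [W]. One step of the proof, Proposition 4.1, is modelled on the relation between the Hennings and WRT invariants of $\mathfrak{sl}_2$ in [CKS].

### 1.3 Mapping classes of infinite order

When $p^e$ is large enough, Theorem 4.2 determines a rational function whose poles lie over the $t_i$. If $r$ is exceptional, this function does not depend on the prime ideal used to define Brauer characters, whereas the $t_i$ do. This leads to a criterion which involves only homology.

**Theorem 5.2.** *Let $r$ be exceptional for $f$, with $\Delta_f(1)$ prime to $Nr$. If a prime power $p^e\geq8g(N-1)$ divides $r$, then some cyclotomic polynomial divides $\Delta_f$ modulo $p$.*

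Our main result is the following.

**Theorem 5.3.** *Let $N\geq2$ and let $f\in\mathrm{MCG}(\Sigma)$ be such that no root of $\Delta_f$ is a root of unity.*

1. *The exceptional levels of $f$ have natural density zero.*
2. *If $\Delta_f(1)=\pm1$, the prime factors of the exceptional levels lie in a finite set.*
3. *If no cyclotomic polynomial divides $\Delta_f$ modulo any prime, every exceptional level divides $(8gN)!$. In particular $f$ satisfies the AMU conjecture for every $N$.*

The hypothesis of part 1 holds for a random mapping class with probability tending to one [R]. Part 2 applies to the monodromy of any fibered knot in a homology sphere whose Alexander polynomial has no cyclotomic factor. It leaves only $(\log X)^{O(1)}$ possible exceptions below $X$. Part 3 applies, for instance, to every mapping class with
$$\Delta_f=x^{10}-x^6+x^5-x^4+1,$$
and all these classes are pseudo-Anosov (Example 5.4).

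The results extend to surfaces with more boundary components: give all components but one the trivial color, and compute $\Delta_f$ on the capped surface.

### 1.4 Perspectives

We do not prove the AMU conjecture in general. Our method leaves the following problems.

- Treat classes having a root of unity as a homological eigenvalue, in particular the Torelli group. Our comparison loses its information when $p\mid\Delta_f(1)$.
- Remove the remaining levels in parts 1 and 2.
- Treat closed surfaces. The proof uses all the boundary colors at once.

## 2. Notations and preliminaries

### 2.1 General notations and conventions

Let $H=H_1(\Sigma;\mathbb Z)$ and $\Delta_f(x)=\det(x-f_*)$. The roots of $\Delta_f$ are algebraic units and are permuted by inversion. The $m$-th cyclotomic polynomial is $\Phi_m$.

Let $T\subset\mathrm{SL}_N(\mathbb C)$ be the diagonal torus, $P$ the weight lattice and $Q\subset\mathbb Z^N$ the root lattice. Products over $\alpha$ run over all the roots. For $\mu\in Q$ put $\|\mu\|=\max_i|\mu_i|$. Let $T_r=\mathrm{Hom}(P/rQ,\mathbb C^\times)\subset T$, and let $T_r^{\mathrm{reg}}$ be the set of $y\in T_r$ with $y^\alpha\neq1$ for all $\alpha$.

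**Lemma 2.1.** *Let $F\in\mathbb C[Q]$ vanish on $T_r^{\mathrm{reg}}$. If all its exponents satisfy $\|\mu\|<r/2-(N-1)$, then $F=0$.*

*Proof.* The product $F\prod_\alpha(1-y^\alpha)$ vanishes on $T_r$. Its exponents have norm less than $r/2$, so they define distinct characters of $T_r$. ∎

Let $\mathfrak p$ be a maximal ideal above $p$ in the ring of algebraic integers, with residue field $k$. Choose a homomorphism $\omega$ from $\bar{\mathbb Q}^\times$ to the roots of unity of order prime to $p$, such that $\omega(a)\equiv a\bmod\mathfrak p$ for every $\mathfrak p$-unit $a$. If $a$ is a root of unity, $\omega(a)$ is its prime-to-$p$ part, which does not depend on $\mathfrak p$.

We denote by $t_1,\dots,t_{2g}$ the images under $\omega$ of the roots of $\Delta_f$. If $f$ acts on a finite dimensional object $Y$ having a character $\mathrm{ch}(Y)$, with generalized eigenspaces $Y_a$, we put
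$$\mathrm{ch}_f(Y)=\sum_a\omega(a)\,\mathrm{ch}(Y_a).$$

### 2.2 The graph algebra

Let $\zeta$ be a root of unity and $q=\zeta^N$. The base ring is $\mathbb Z[\zeta]$ or a field. Let $\mathcal O_q=\mathcal O_q(\mathrm{SL}_N)$, with generators $x_{ij}$. Its comodules of finite rank form a ribbon category $\mathcal C$, with $R$-matrix $R=a_i\otimes b_i$ and ribbon element $v$.

The algebra $\mathcal L=\mathcal L_{g,0}$ is generated by the coefficients of invertible matrices $B(i),A(i)$, for $1\le i\le g$. There is one such matrix for each generator of $\pi_1(\Sigma)$ and each object of $\mathcal C$. Besides naturality and fusion, they satisfy
$$\begin{aligned}R_{12}U(i)_1R_{21}U(i)_2&=U(i)_2R_{12}U(i)_1R_{21},\\ R_{12}U(i)_1R_{12}^{-1}U'(j)_2&=U'(j)_2R_{12}U(i)_1R_{12}^{-1}\qquad(i<j),\\ R_{12}B(i)_1R_{21}A(i)_2&=A(i)_2R_{12}B(i)_1R_{12}^{-1},\end{aligned}\tag{2.1}$$
where $U,U'$ stand for $A$ or $B$. We use three standard facts. See [F, §§5.1, 5.3] for Hopf algebras and [BBJ] for ribbon categories.

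**(G1)** Ordered products give an isomorphism of comodules $\mathcal A^{\otimes2g}\cong\mathcal L$. Here $\mathcal A=\mathcal L_{0,1}$ is the coend of $\mathcal C$. It is $\mathcal O_q$ with the adjoint coaction and the product $\varphi*\psi=\varphi(?\,b_jS(b_i))\,\psi(a_i\,?\,a_j)$.

**(G2)** The group $\mathrm{MCG}(\Sigma)$ acts by automorphisms $\tilde f$ of the comodule algebra $\mathcal L$. The matrix of a generator $u$ is sent to the word $f(u)$ evaluated on the matrices, multiplied by a power of $v$.

**(G3)** These constructions make sense in any ribbon category and are natural under ribbon functors. For the category $\mathrm{Rep}(G)$ of an algebraic group, they give the functions on $\mathrm{Hom}(\pi_1(\Sigma),G)=G^{2g}$ with the usual action.

### 2.3 The semisimple theory

In this section and the next, $\zeta=e^{i\pi/Nr}$ with $r>N$, and the base field is $\bar{\mathbb Q}$.

Let $\mathcal F$ be the category of tilting objects of $\mathcal C$ modulo negligible morphisms. It is modular, and its simple objects $L_\lambda$ are indexed by the fundamental alcove. The characters of negligible tilting objects vanish on $T_r^{\mathrm{reg}}$, and an object of $\mathcal F$ is determined by the restriction of its character to $T_r^{\mathrm{reg}}$ [AP, BK].

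Let $\mathcal A_{\mathcal F}=\bigoplus_\lambda L_\lambda^*\otimes L_\lambda$, and let $\mathcal M_r$ be the graph algebra of $\mathcal F$. Put
$$\mathcal V=\mathcal A_{\mathcal F}^{\otimes g}=\bigoplus_\lambda V_{r,\lambda}\otimes L_\lambda .$$
The multiplicity space $V_{r,\lambda}$ is the space of $\rho_{r,\lambda}$. There is an isomorphism of algebras
$$\mathcal M_r\cong\mathcal V\otimes\mathcal V^*,\tag{2.2}$$
under which $\tilde f$ is conjugation by the WRT operator of $f$; see [AS] and [F, §§5.3, 5.4]. In topological terms, $\mathrm{Hom}(X,\mathcal M_r)$ is the skein module of the handlebody $\Sigma\times[0,1]$ with one marked point. It is therefore the state space of the double of $\Sigma$, and (2.2) is the gluing formula.

**Lemma 2.2.** *If $r$ is exceptional for $f$, then $\mathrm{ch}_f(\mathcal M_r)$ is the same for all $\mathfrak p$ above $p$.*

*Proof.* Dehn twists act on $\mathcal V$ by operators of finite order. A product of these operators lifts $f$, and its determinant on each $V_{r,\lambda}$ is a root of unity. Since it has finite projective order on each $V_{r,\lambda}$, it has finite order. Thus the eigenvalues of $\tilde f$ on $\mathcal M_r$ are roots of unity. ∎

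### 2.4 Tilting complexes

The derived category $D^b(\mathcal C)$ is equivalent to the homotopy category of bounded complexes of tilting objects. Passing to $\mathcal F$ and taking cohomology gives a functor $\Psi=(\Psi^i)_{i\in\mathbb Z}$ from $\mathcal C$ to graded objects of $\mathcal F$; see [O, Gr]. It is braided monoidal and sends short exact sequences to long exact sequences. We extend it to all comodules by filtered colimits. For $Y$ finite dimensional,
$$\mathrm{ch}(Y)=\sum_i(-1)^i\,\mathrm{ch}\,\Psi^i(Y)\quad\text{on }T_r^{\mathrm{reg}}.\tag{2.3}$$

Let $\nabla(\lambda)$ be the induced module of highest weight $\lambda$. If $\lambda$ is singular for the dot action of the affine Weyl group, then $\Psi(\nabla(\lambda))=0$, because all tilting objects of its block are negligible. If $\lambda=w\cdot\lambda_0$ with $\lambda_0$ in the fundamental alcove, then
$$\Psi(\nabla(\lambda))=L_{\lambda_0},\quad\text{placed in degree }-\mathrm{length}(w).\tag{2.4}$$
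This follows by induction from the wall-crossing sequences $0\to\nabla(w\cdot\lambda_0)\to Y\to\nabla(ws\cdot\lambda_0)\to0$. The middle term is translated from a singular block, so $\Psi(Y)=0$.

## 3. The restricted graph algebra

The main results of this section are

- the change of level modulo $p$ (Proposition 3.2);
- the non-vanishing of the trace on the top weight space (Proposition 3.3).

### 3.1 The Frobenius subalgebra

Let $n\geq1$ and assume that $\Phi_{2Nn}(\zeta)=0$ in the base ring, so that $q^n=-1$. We use the quantum Frobenius morphism in the following form; see [L, §33.2, Ch. 35], [PW, Ch. 7] and [Ne].

**(F1)** The elements $x_{ij}^n$ generate a Hopf subalgebra $\mathcal O'\cong\mathcal O_\epsilon(\mathrm{SL}_N)$ of $\mathcal O_q$, where $\epsilon=(-1)^n$. In $\mathcal O_q(\mathrm{GL}_N)$, the element $\det_q^n$ is the $\epsilon$-determinant of $(x_{ij}^n)$.

**(F2)** Let $Z_0\subset\mathcal O'$ be spanned by the products of the $x_{ij}^n$ whose length is divisible by $N$. Over a field, the $Z_0$-comodules are the $\mathcal O_q$-comodules with weights in $nQ$. On a tensor product involving one of them, $R$ reduces to its diagonal part $q^{(\lambda,\mu)}=\pm1$. They are therefore transparent, meaning that their double braiding with any object is trivial. They form a ribbon category equivalent to $\mathrm{Rep}(G)$, where $G=\mathrm{PGL}_N$, and the equivalence divides weights by $n$.

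Let $Z_n=Z_0^{\otimes2g}\subset\mathcal L$. By (2.1) and transparency it is a central subalgebra in the braided sense. It is stable under $\mathrm{MCG}(\Sigma)$, and by (G3) it corresponds to $\mathcal O(G^{2g})$. Let $\mathfrak m_n\subset Z_n$ be the ideal of the trivial homomorphism $\pi_1(\Sigma)\to G$. The *restricted graph algebra* is
$$\bar{\mathcal L}_n=\mathcal L/\mathcal L\mathfrak m_n .$$
It carries an action of $\mathrm{MCG}(\Sigma)$, and its construction commutes with base change.

**Lemma 3.1.** *The $Z_n$-module $\mathcal L$ is projective. The module $\bar{\mathcal L}_n$ is finitely generated and projective over the base ring, with character*
$$\mathrm{ch}(\bar{\mathcal L}_n)=\Big(Nn^{N-1}\prod_\alpha\big(1+y^\alpha+\dots+y^{(n-1)\alpha}\big)\Big)^{2g}.\tag{3.1}$$

*Proof.* The algebra $\mathcal O_q(\mathrm{GL}_N)$ is free over the subalgebra generated by the $x_{ij}^n$ and $\det_q^{-n}$. A basis is given by the ordered monomials with exponents less than $n$.

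Multiplying the first row by a variable $z$ identifies $\mathcal O_q(\mathrm{GL}_N)$ with $\mathcal O_q[z^{\pm1}]$, and this subalgebra with $\mathcal O'[z^{\pm n}]$. Setting $z^n=1$, we find that $\mathcal O_q^{\oplus n}$ is free over $\mathcal O'$ on the same monomials.

The algebra $\mathcal O'$ is strongly $\mathbb Z/N$-graded with neutral part $Z_0$, so it is projective over $Z_0$. Let $Z_0^+$ be the augmentation ideal. Then $\mathcal O'/\mathcal O'Z_0^+$ is the group algebra of $\mathbb Z/N$, in weight zero. Hence $\mathcal O_q$ is projective over $Z_0$, and $\mathcal O_q/\mathcal O_qZ_0^+$ has the character inside the large parentheses of (3.1).

Let $\varphi\in\mathcal O_q$ and $\psi\in Z_0$ be homogeneous for the left and right weights. By (G1) and (F2), $\varphi*\psi=\pm\varphi\psi$. The sign is a bicharacter in the right weight of $\varphi$ and the adjoint weight of $\psi$. Twisting by a bicharacter preserves the projectivity of graded modules. Moreover $\mathcal A*Z_0^+=\mathcal O_qZ_0^+$, since $Z_0^+$ is graded by adjoint weights. The lemma follows by taking the tensor product of $2g$ copies. ∎

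### 3.2 Change of level modulo $p$

Let $r=dn$ with $d=p^e$, and let $\zeta=e^{i\pi/Nr}$. Raising the $p$-primary part of $\zeta$ to the power $d$ gives a primitive $2Nn$-th root of unity $\zeta'$. It is congruent to $\zeta$ modulo every $\mathfrak p$ above $p$. We form $\bar{\mathcal L}_r$ with $\zeta$ and $\bar{\mathcal L}_n$ with $\zeta'$.

**Proposition 3.2.** *For every mapping class $f$, we have the identity of Laurent polynomials*
$$\mathrm{ch}_f(\bar{\mathcal L}_r)=\mathrm{ch}_f(\bar{\mathcal L}_n)\prod_{i=1}^{2g}\prod_\beta\Big(1+t_iy^{n\beta}+\dots+(t_iy^{n\beta})^{d-1}\Big),$$
*where $\beta$ runs over the roots and $N-1$ copies of $0$.*

*Proof.* By Lemma 3.1, both characters can be computed after reduction to $k$. There the two graph algebras coincide, and $Z_r\subset Z_n$.

Under the equivalence (F2) for $n$, comodules with weights in $rQ$ correspond to representations of $G$ with weights in $dQ$. These are the representations which factor through the $e$-th Frobenius morphism. Thus $Z_n/Z_n\mathfrak m_r$ corresponds to the algebra of the $e$-th Frobenius kernel of $G^{2g}$.

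Filter this algebra by the powers of $\mathfrak m_n$. The associated graded algebra $S$ is the symmetric algebra on
$$\mathfrak m_n/\mathfrak m_n^2=H\otimes\mathrm{Lie}(G)^*,$$
modulo the ideal generated by $d$-th powers. By (G2), $f$ acts on this space by $f_*\otimes\mathrm{id}$. Triangularizing $f_*$ over $k$ shows that the Brauer character of $S$ is the double product in the statement.

Since $\mathcal L$ is flat over $Z_n$, the corresponding filtration of $\bar{\mathcal L}_r$ has associated graded $\bar{\mathcal L}_n\otimes S$. This identification respects the weights and the action of $f$. ∎

### 3.3 The top weight space

We work over $\bar{\mathbb Q}$. Grade $\mathcal L=\bigoplus_j\mathcal L_j$ by the height of the weights, and let $Y$ be the part of $\bar{\mathcal L}_r$ of highest degree. By (3.1) it is a single weight space, and $\dim Y=|P/rQ|^{2g}$.

We show that $Y$ is an irreducible Heisenberg module. For $\mathfrak{sl}_2$, the Heisenberg group also appears in the homological model of [DM].

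**Proposition 3.3.** *If $\Delta_f(1)$ is prime to $Nr$, the trace of $\tilde f$ on $Y$ is an algebraic unit.*

*Proof.* Consider the ideals $J^+=\sum_{j>0}\mathcal L_j\mathcal L_{-j}$ and $J^-=\sum_{j>0}\mathcal L_{-j}\mathcal L_j$ of $\mathcal L_0$. Elements of positive degree annihilate $Y$ on both sides. So $Y$ is a left $\mathcal L_0/J^-$-module and a right $\mathcal L_0/J^+$-module, and the two actions commute.

Take the matrices $B(i)^{\pm1},A(i)^{\pm1}$ in the fundamental representations. Let $a$ index a highest weight vector, and call $U^a_a$ the corner of a matrix $U$. In
$$(UU')^a_a=\sum_sU^a_s\,U'^s_a,$$
the terms with $s\neq a$ all lie in one of the ideals $J^\pm$, always the same one. With lowest weight vectors they lie in the other. Modulo the relevant ideal, corners are thus multiplicative, and in particular invertible.

The matrix $R$ acts by $q^{(\lambda,\mu)}$ on a product of two highest, or two lowest, weight vectors of weights $\lambda,\mu$. Take corners in (2.1), discarding the same terms. All corners commute, except that those of $A(i)$ and $B(i)$ commute up to $q^{2(\lambda,\mu)}$.

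Using both sides, we get a projective representation $\gamma\mapsto X_\gamma$ of $(H\otimes P)^2$ on $Y$. Its commutator form has radical $(H\otimes rQ)^2$. Let $\Gamma=(H\otimes P/rQ)^2$. Irreducible representations with this commutator form have dimension $|\Gamma|^{1/2}=\dim Y$. Hence $Y$ is irreducible. Choosing one $X_\gamma$ for each $\gamma\in\Gamma$ gives a basis of $\mathrm{End}(Y)$, with
$$\mathrm{tr}(X_\gamma X_{\gamma'}^{-1})=\delta_{\gamma,\gamma'}\dim Y.$$

By (G2) and the multiplicativity of corners, $\tilde fX_\gamma\tilde f^{-1}$ is proportional to $X_{f_*\gamma}$. So $X_\gamma\tilde fX_\gamma^{-1}$ is proportional to $X_{\gamma-f_*\gamma}\tilde f$. By hypothesis $1-f_*$ is bijective on $\Gamma$. The operators $X_\gamma\tilde fX_\gamma^{-1}$ therefore form a basis of $\mathrm{End}(Y)$, with dual basis $X_\gamma\tilde f^{-1}X_\gamma^{-1}/\dim Y$. Expanding the identity in this basis and taking traces gives
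$$\dim Y=\frac{|\Gamma|}{\dim Y}\,\mathrm{tr}(\tilde f)\,\mathrm{tr}(\tilde f^{-1}).$$
Thus $\mathrm{tr}(\tilde f)\,\mathrm{tr}(\tilde f^{-1})=1$. Both traces are algebraic integers, by Lemma 3.1. ∎

## 4. Comparison with the WRT representations

We first compare $\bar{\mathcal L}_r$ and $\mathcal M_r$ at the same level, over $\bar{\mathbb Q}$. We then change the level.

**Proposition 4.1.** *There are finite dimensional representations $E^i$ of $\mathrm{MCG}(\Sigma)$, almost all zero, and equivariant isomorphisms $\Psi^i(\bar{\mathcal L}_r)\cong E^i\otimes\mathcal M_r$.*

*Proof.* By (2.2), the functor $X\mapsto\mathcal V\otimes X\otimes\mathcal V^*$ is an equivalence from $\mathcal F$ to the category of $\mathcal M_r$-bimodules in $\mathcal F$. Call a bimodule *trivial* if it is a sum of copies of $\mathcal M_r$. Subquotients and extensions of trivial bimodules are trivial.

• *The objects $\Psi^i(\mathcal L)$.* The comodule $\mathcal A$ has a filtration with one quotient $\nabla(\lambda^*)\otimes\nabla(\lambda)$ for each dominant weight $\lambda$ [PW]. By (2.4), this quotient contributes $L_{\lambda_0}^*\otimes L_{\lambda_0}$ in degree $-2\,\mathrm{length}(w)$ if $\lambda=w\cdot\lambda_0$, and nothing if $\lambda$ is singular.

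All these degrees are even, so the connecting maps vanish. Hence $\Psi^{-2j}(\mathcal A)$ is a sum of copies of $\mathcal A_{\mathcal F}$, one for each dominant alcove of length $j$, and the other $\Psi^i(\mathcal A)$ are zero. In degree zero, the isomorphism $\mathcal A_{\mathcal F}\to\Psi^0(\mathcal A)$ is induced by the coefficient maps of tilting objects.

By (G1) and (G3), it follows that $\Psi^0(\mathcal L)=\mathcal M_r$ as an algebra with an action of $\mathrm{MCG}(\Sigma)$. In particular each $\Psi^i$ sends $\mathcal L$-bimodules to $\mathcal M_r$-bimodules.

It also follows that, as an object, $\Psi^i(\mathcal L)$ is a sum of finitely many copies of $\mathcal M_r$, say $c$ copies. Write this bimodule as $\mathcal V\otimes X\otimes\mathcal V^*$. The character $\mathrm{ch}(\mathcal V)=(\sum_\lambda|\mathrm{ch}\,L_\lambda|^2)^g$ is positive on $T_r^{\mathrm{reg}}$. So $\mathrm{ch}(X)=c$ on that set, and $X=\mathbf 1^{\oplus c}$. Thus $\Psi^i(\mathcal L)$ is a trivial bimodule.

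• *The objects $\Psi^i(\bar{\mathcal L}_r)$.* The variety $G^{2g}$ is smooth and $G$ is linearly reductive. Hence $Z_r/\mathfrak m_r$ has a finite resolution by direct summands of modules $Z_r\otimes W$, where $W$ is a finite dimensional comodule with weights in $rQ$.

Tensor this resolution with $\mathcal L$ over $Z_r$. By Lemma 3.1 we get a finite resolution of $\bar{\mathcal L}_r$ by summands of the $\mathcal L\otimes W$. It is a resolution by $\mathcal L$-bimodules, since $Z_r$ is central and $W$ is transparent.

The functor $\Psi$ is braided, so each $\Psi^j(W)$ is transparent in $\mathcal F$. By modularity it is a sum of unit objects. Therefore $\Psi(\mathcal L\otimes W)=\Psi(\mathcal L)\otimes\Psi(W)$ is a trivial bimodule in each degree. By the long exact sequences, so is $\Psi(\bar{\mathcal L}_r)$.

• *Equivariance.* Let $E^i$ be the space of bimodule maps $\mathcal M_r\to\Psi^i(\bar{\mathcal L}_r)$, on which $f$ acts by conjugation by $\tilde f$. The evaluation map $E^i\otimes\mathcal M_r\to\Psi^i(\bar{\mathcal L}_r)$ is equivariant. It is an isomorphism because the target is trivial. The finiteness assertions hold because $\bar{\mathcal L}_r$ is finite dimensional. ∎

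From now on we write
$$\Theta=\mathrm{ch}_f(\bar{\mathcal L}_n),\qquad D=\prod_{i=1}^{2g}\prod_\alpha(1-t_iy^{n\alpha}).$$
By (3.1), the exponents of $\Theta$ have norm at most $2g(N-1)(n-1)$. Those of $D$ have norm at most $2g(N-1)n$.

**Theorem 4.2.** *Let $r=p^en$ and assume that $p\nmid\Delta_f(1)$. There is a constant $\kappa$ such that*
$$\kappa\;\mathrm{ch}_f(\mathcal M_r)\,D=\Theta\quad\text{on }T_r^{\mathrm{reg}}.$$
*If $p^e\geq8g(N-1)$ and the Laurent polynomial $\Theta$ is non-zero, then $\kappa\neq0$.*

*Proof.* Apply (2.3) to each generalized eigenspace of $\tilde f$ in $\bar{\mathcal L}_r$. By Proposition 4.1 and the multiplicativity of $\omega$,
$$\mathrm{ch}_f(\bar{\mathcal L}_r)=\Big(\sum_i(-1)^i\,\mathrm{ch}_f(E^i)\Big)\,\mathrm{ch}_f(\mathcal M_r)\quad\text{on }T_r^{\mathrm{reg}}.$$
The factor in parentheses is a constant.

Now use Proposition 3.2, with $d=p^e$. By hypothesis $t_i\neq1$, and so $t_i^d\neq1$. For $y\in T_r$, the factor indexed by $(i,\beta)$ equals $(1-t_i^d)/(1-t_iy^{n\beta})$. Hence $\mathrm{ch}_f(\bar{\mathcal L}_r)$ is a non-zero constant times $\Theta/D$ on $T_r$. This gives the formula. If $\kappa=0$ and $p^e\geq8g(N-1)$, then $\Theta=0$ by Lemma 2.1. ∎

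## 5. Mapping classes of infinite order

### 5.1 The Galois argument

**Proposition 5.1.** *Let $r=p^en$ be exceptional for $f$, with $p^e\geq8g(N-1)$ and $p\nmid\Delta_f(1)$. Assume that $\Theta\neq0$ for every $\mathfrak p$ above $p$. Then one of the $t_i$ has all its Galois conjugates among $t_1,\dots,t_{2g}$.*

*Proof.* Fix $\mathfrak p$. As a Laurent polynomial in $y_1$, $D$ has extreme degrees $\pm2g(N-1)n$. The degrees of $\Theta$ lie strictly between these two values, so $D$ does not divide $\Theta$ in $\mathbb C[Q]$.

Roots are primitive in $Q$. The prime factors of $D$ are therefore the $y^\alpha-u$ with $u^n\in\{t_1,\dots,t_{2g}\}$. Choose one which divides the reduced denominator of $\Theta/D$, and put $t=u^n$.

Let $\sigma\in\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$. Let $\Theta',D',\kappa'$ be defined with $\sigma\mathfrak p$ in place of $\mathfrak p$, and with the same $\zeta$. Since $\Delta_f$ has rational coefficients, $D'$ is obtained from $D$ by replacing each $t_i$ with $\sigma(t_i)$.

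By Lemma 2.2 and Theorem 4.2, the Laurent polynomial
$$\kappa'\Theta D'-\kappa\Theta'D$$
vanishes on $T_r^{\mathrm{reg}}$. Its exponents have norm at most
$$2g(N-1)(2n-1)<r/2-(N-1),$$
so it is zero by Lemma 2.1.

As $\kappa$ and $\kappa'$ are non-zero, $\Theta/D$ and $\Theta'/D'$ have the same reduced denominator. Thus $y^\alpha-u$ divides $D'$, and $t$ is one of the $\sigma(t_i)$. In other words $\sigma^{-1}(t)\in\{t_1,\dots,t_{2g}\}$ for every $\sigma$. ∎

**Theorem 5.2.** *Let $r$ be exceptional for $f$, with $\Delta_f(1)$ prime to $Nr$. If a prime power $p^e\geq8g(N-1)$ divides $r$, then some cyclotomic polynomial divides $\Delta_f$ modulo $p$.*

*Proof.* Let $\mathfrak p$ be any prime above $p$. The top coefficient of $\mathrm{ch}_f(\bar{\mathcal L}_r)$ is congruent modulo $\mathfrak p$ to the trace of Proposition 3.3, so it is non-zero. By Proposition 3.2, $\Theta\neq0$.

By Proposition 5.1, some $\Phi_m$ divides $\prod_i(x-t_i)$. This product is congruent to $\Delta_f$ modulo $\mathfrak p$. ∎

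### 5.2 Exceptional levels

**Theorem 5.3.** *Let $N\geq2$ and let $f\in\mathrm{MCG}(\Sigma)$ be such that no root of $\Delta_f$ is a root of unity.*

1. *The exceptional levels of $f$ have natural density zero.*
2. *If $\Delta_f(1)=\pm1$, the prime factors of the exceptional levels lie in a finite set.*
3. *If no cyclotomic polynomial divides $\Delta_f$ modulo any prime, every exceptional level divides $(8gN)!$.*

*Proof.* 1) Let $\lambda_1,\dots,\lambda_{2g}$ be the roots of $\Delta_f$ and let $K$ be their field. They are units of infinite order. So for every large prime $\ell$, none of them is an $\ell$-th power in $K$. The same holds in $K(\mu_\ell)$, whose degree over $K$ is prime to $\ell$. Fix such a prime $\ell>\max(N,2g+1)$.

The Galois group of $K(\mu_\ell,\lambda_1^{1/\ell},\dots,\lambda_{2g}^{1/\ell})$ over $K(\mu_\ell)$ is an $\mathbb F_\ell$-vector space. Each $\lambda_i$ defines a non-zero linear form on it. As $\ell>2g$, there is an element on which none of these forms vanishes.

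By Chebotarev's theorem there is a set $\mathcal P$ of primes, of positive density, with the following property: each $p\in\mathcal P$ splits completely in $K(\mu_\ell)$, and no root of $\Delta_f$ in $\mathbb F_p$ is an $\ell$-th power. All these roots then have order divisible by $\ell$. We remove from $\mathcal P$ the primes less than $8g(N-1)$.

We claim that no level $r=pn$ with $p\in\mathcal P$ and $\ell\nmid r$ is exceptional. Suppose that one is. Replace $f$ by a power whose exponent is prime to $\ell$, chosen so that $\omega(a)$ has $\ell$-power order for every eigenvalue $a$ on $H$ or on $\bar{\mathcal L}_n$, and for every $\mathfrak p$ above $p$. This is possible because these eigenvalues are units of a single number field. The level $r$ remains exceptional.

Now each $t_i$ is a non-trivial root of unity of $\ell$-power order. In particular $p\nmid\Delta_f(1)$. Modulo a prime above $\ell$,
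$$\Theta(1)\equiv\dim\bar{\mathcal L}_n=\big(Nn^{N^2-1}\big)^{2g}\not\equiv0 .$$
So Proposition 5.1 applies, and some $t_i$ has at most $2g$ conjugates. But each $t_i$ has at least $\ell-1>2g$ conjugates. This proves the claim.

The series $\sum_{p\in\mathcal P}1/p$ diverges, so the integers with no prime factor in $\mathcal P$ have density zero. The exceptional levels therefore have upper density at most $1/\ell$. Since $\ell$ is arbitrarily large, their density is zero.

2) Let $p\geq8g(N-1)$ be a prime dividing an exceptional level. By Theorem 5.2, $p$ divides the resultant of $\Delta_f$ and some $\Phi_m$ of degree at most $2g$. There are finitely many such resultants, and none is zero.

3) The hypothesis applied to $\Phi_1$ gives $\Delta_f(1)=\pm1$. By Theorem 5.2, every prime power dividing an exceptional level is less than $8g(N-1)$. ∎

**Example 5.4.** Let
$$\Delta=x^{10}-x^6+x^5-x^4+1=x^5F(x+x^{-1}),\qquad F(s)=1+s(s^2-1)(s^2-4).$$
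We check the hypothesis of part 3. Only the $\Phi_m$ of degree at most $10$ need to be considered.

For $m=1,2,3,4,6$, it is enough to note that $F(0)=F(\pm1)=F(\pm2)=1$. For the other $m$, let $\psi_m$ be the minimal polynomial of $2\cos(2\pi/m)$. We must show that the remainder of $F$ modulo $\psi_m$ has coprime coefficients.

For $m=8,12,16,20,24$, the polynomial $\psi_m$ is even and $F-1$ is odd, so the remainder has constant term $1$. For the odd values of $m$, the remainders of $F-1$ are as follows.

| $m$ | remainder of $F-1$ |
|---|---|
| $5$ | $-s+2$ |
| $7$ | $s^2-s-2$ |
| $9$ | $-s^2-2s+2$ |
| $11$ | $-s^4-s^3+3s^2+s-1$ |
| $15$ | $-s-1$ |

Each is non-constant with leading coefficient $\pm1$. The remaining values $m=10,14,18,22,30$ follow by changing $s$ into $-s$.

The polynomial $\Delta$ is the Alexander polynomial of a fibered knot of genus $5$ [B]. It is the minimal polynomial of a Salem number, and it is not a polynomial in $x^j$ for any $j>1$. By the homological criterion of [CB], every $f$ with $\Delta_f=\Delta$ is pseudo-Anosov. These classes form a union of cosets of the Torelli group, and all of them satisfy the AMU conjecture for every $N$.

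The powers of $\Delta$ also satisfy the hypothesis of part 3. Indeed, modulo $p$, every $\Phi_m$ is a power of a squarefree $\Phi_{m'}$ with $p\nmid m'$. This gives examples in every genus divisible by $5$. △

## References

[AGS] A. Alekseev, H. Grosse, V. Schomerus, *Combinatorial quantization of the Hamiltonian Chern–Simons theory I*, Comm. Math. Phys. 172 (1995).

[AMU] J. E. Andersen, G. Masbaum, K. Ueno, *Topological quantum field theory and the Nielsen–Thurston classification of $M(0,4)$*, Math. Proc. Cambridge Philos. Soc. 141 (2006).

[AP] H. H. Andersen, J. Paradowski, *Fusion categories arising from semisimple Lie algebras*, Comm. Math. Phys. 169 (1995).

[AS] A. Alekseev, V. Schomerus, *Representation theory of Chern–Simons observables*, Duke Math. J. 85 (1996).

[B] G. Burde, *Alexanderpolynome Neuwirthscher Knoten*, Topology 5 (1966).

[BBJ] D. Ben-Zvi, A. Brochier, D. Jordan, *Integrating quantum groups over surfaces*, J. Topol. 11 (2018).

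[BK] B. Bakalov, A. Kirillov, *Lectures on tensor categories and modular functors*, AMS, 2001.

[BR] E. Buffenoir, P. Roche, *Two dimensional lattice gauge theory based on a quantum group*, Comm. Math. Phys. 170 (1995).

[CB] A. Casson, S. Bleiler, *Automorphisms of surfaces after Nielsen and Thurston*, Cambridge University Press, 1988.

[CKS] Q. Chen, S. Kuppum, P. Srinivasan, *On the relation between the WRT invariant and the Hennings invariant*, Math. Proc. Cambridge Philos. Soc. 146 (2009).

[D] R. Detcherry, *The Andersen–Masbaum–Ueno conjecture for the derived subgroup of the Johnson kernel*, arXiv:2603.29397.

[DK] R. Detcherry, E. Kalfagianni, *Quantum representations and monodromies of fibered links*, arXiv:1711.03251.

[DM] M. De Renzi, J. Martel, *Homological construction of quantum representations of mapping class groups*, arXiv:2212.10940.

[EJ] J. K. Egsgaard, S. F. Jørgensen, *The homological content of the Jones representations at $q=-1$*, arXiv:1402.6059.

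[F] M. Faitg, *Mapping class groups, skein algebras and combinatorial quantization*, thesis, arXiv:1910.04110.

[GM] P. Gilmer, G. Masbaum, *Irreducible factors of modular representations of mapping class groups arising in integral TQFT*, Quantum Topol. 5 (2014); *An application of TQFT to modular representation theory*, Invent. Math. 210 (2017).

[Gr] J. Gruber, *On minimal tilting complexes in highest weight categories*, Algebr. Represent. Theory 26 (2023).

[KM] E. Kalfagianni, J. Melby, *Constructions of $q$-hyperbolic knots*, arXiv:2304.00682.

[L] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.

[MS] J. Marché, R. Santharoubane, *Asymptotics of quantum representations of surface groups*, arXiv:1607.00664.

[Ne] C. Negron, *Log-modular quantum groups at even roots of unity and the quantum Frobenius I*, Comm. Math. Phys. 382 (2021).

[O] V. Ostrik, *Tensor ideals in the category of tilting modules*, Transform. Groups 2 (1997).

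[PW] B. Parshall, J.-P. Wang, *Quantum linear groups*, Mem. Amer. Math. Soc. 89 (1991).

[R] I. Rivin, *Walks on groups, counting reducible matrices, polynomials, and surface and free group automorphisms*, Duke Math. J. 142 (2008).

[S] R. Santharoubane, *Limits of the quantum SO(3) representations for the one-holed torus*, arXiv:1202.1813.

[W] S. Willetts, *A unification of the ADO and colored Jones polynomials of a knot*, Quantum Topol. 13 (2022).
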